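\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{counter}[lemma]{Counter-example}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\bv}{\bar v}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Div}{Div}
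\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GE}{GE}

\title{Well-orderings and the determinant conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove L\"uck's determinant conjecture for all bi-orderable groups. To this
end we impose a well-ordering condition on
matrices indexed by cosets, where it supports a Euclidean algorithm. It
follows that the Fuglede--Kadison determinant is bounded below by the leading
coefficient of the Dieudonn\'e determinant, and that this coefficient is an
integer for integral matrices.
\end{abstract}

\section{Introduction}

The Fuglede--Kadison determinant extends the Mahler measure of a polynomial to
matrices over the group ring of any group $G$. L\"uck's \emph{determinant
conjecture} \cite[Conjecture 13.2]{lueck} asserts that it is at least $1$ for
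every matrix over $\Z G$. This inequality underlies the approximation of
$L^2$-Betti numbers and the homotopy invariance of $L^2$-torsion
\cite{schick}. Elek and Szab\'o \cite{es} proved it for sofic groups, and a
counter-example for general groups was recently announced \cite{openai}. The
question is thus which groups satisfy it, and whether it can hold for a reason
other than approximation by finite structures.

We answer this for \emph{bi-orderable} groups, those which admit a total order
invariant under multiplication on both sides. To our knowledge, neither
soficity nor the determinant conjecture was known for this class. Our model is
the case of $\Z$, where there are two steps: the lowest coefficient of a
nonzero determinant is an integer, and Jensen's formula bounds it by the
Mahler measure. If $G$ is bi-ordered, then $\C G$ embeds in the division ring
of series with well-ordered support. A nonsingular matrix $A$ then has a
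Dieudonn\'e determinant, which has a leading coefficient $\lc\det A$. We
prove that both steps survive:
\[
  \Delta(A)\ge|\lc\det A|\quad\text{over }\C G,
  \qquad\qquad
  \lc\det A\in\Z\quad\text{over }\Z G,
\]
where $\Delta$ is the Fuglede--Kadison determinant. The conjecture follows,
including for singular and rectangular matrices.

The difficulty is that $\det A$ is now an infinite series, produced by
divisions. Its leading term may appear only after transfinitely many
cancellations, and there is no visible reason for denominators or poles to
disappear. Induction over subgroups does not help, since the chain of convex
subgroups may descend forever.

We get around this with matrices whose positions $(g,h)$ have their
displacements $hg^{-1}$ in a well-ordered subset of $G$. This condition can be
read as an instance of the way Tasson and
Vaux \cite{tv} construct finiteness spaces by \emph{transport}: a set of
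compound objects is declared finitary when its image in a known finiteness
space is.
Our matrices include the multiplications by series. They can be
modified one column at a time, and each has a least displacement, which tells
us where to pivot. This is enough to run Euclid's algorithm, and to prove that
the total multiplicity of a conjugacy class of primes in $\det A$ is the
weighted length of a module, hence is nonnegative.

Applied to prime numbers, this gives integrality. The inequality comes from
applying it to the primes of a noncommutative polynomial ring attached to each
jump in the chain of convex subgroups. These primes play the part of the zeros
in Jensen's formula.

\subsubsection*{Related and future work.}
Finiteness spaces are due to Ehrhard \cite{ehrhard}. Blute, Cockett, Jacqmin
and Scott \cite{bcjs} related them to generalized power series. Inverting
monotone operators on such series is a technique of Dubrovin, for which we
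refer to Gr\"ater \cite{graeter}. The algebraic part of
Proposition~\ref{prop:rational} is close to the normal forms given there.
Arguments by leading coefficients, as in Lemma~\ref{lem:Lambda}, are classical
for rings of series \cite{ribenboim}, and Lemma~\ref{lem:negligible} belongs
to the dimension theory of Brookes and Groves \cite{bg}. We pass from series
to operators by the theorems of Hughes \cite{hughes} and of Jaikin-Zapirain
and L\'opez-\'Alvarez \cite{jl}.

For $1\times1$ matrices, our inequality is a case of Jensen's inequality in
subdiagonal algebras \cite{arveson,labuschagne}. For larger matrices, Wang,
Wang and Yang \cite{wwy} combine Jensen's formula with Ore localization to
prove positivity of determinants over extensions of torsion-free abelian
groups by $\Z$. Bi-orderable groups, however, cannot all be reached from $\Z$
by extensions and limits, as Thompson's group $F$ shows \cite{boss}. That
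group is now known to be sofic \cite{cjm}. Our proof uses no approximation,
and also covers groups such as that of Monod \cite{monod}, whose soficity we
do not know.

The next case to consider is that of locally indicable groups. They carry
orders with similar jumps, but these are only left-invariant, and our choice
of pivot needs invariance on both sides. For general left-orderable groups,
even the existence of a division ring of fractions is open \cite{md}.

\subsubsection*{Outline of the paper and main results.}
Section~\ref{sec:prelim} collects what we need on ordered groups and
determinants. Section~\ref{sec:transport} constructs operators,
and splits $\log\Delta$ into contributions of the jumps
(Corollary~\ref{cor:split}). Section~\ref{sec:euclid} contains the Euclidean
algorithm and the resulting Gauss lemma (Proposition~\ref{prop:gauss}).
Section~\ref{sec:primes} deduces that each contribution is nonnegative
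(Proposition~\ref{prop:positive}). The conjecture is proved in
section~\ref{sec:main} (Theorem~\ref{thm:main}).

\section{Ordered groups and determinants}
\label{sec:prelim}

\subsection{Notations}

A matrix over a group ring involves finitely many group elements, so we fix a
\emph{countable} bi-ordered group $G$. We write $x^g=g^{-1}xg$. Modules are
right modules.

The convex subgroups of $G$ form a chain, which is stable under conjugation.
A \emph{jump} is a pair $(N,H)$ of consecutive convex subgroups; we often name
it by $H$ alone. Each $g\ne1$ lies in $H\setminus N$ for exactly one jump. The
subgroup $N$ is normal in $H$, and H\"older's theorem gives an order embedding
$\varphi:H/N\to\R$, unique up to a positive factor. For any convex $H$, the
set $G/H$ is totally ordered, and the coset $\omega gH$ is nondecreasing in
$\omega\in G$ and strictly increasing in $gH$.

By Neumann's lemma \cite{neumann}, the product of two well-ordered subsets of
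$G$ is well-ordered, and so is the monoid generated by a well-ordered set of
elements $>1$. The complex series with well-ordered support form the
Malcev--Neumann division ring $V=\C((G))$. For $K\le G$, let
$D(K)\subseteq\C((K))$ be the division subring generated by $\C K$.

For $x\in V$ and $X\subseteq G$, we write $x|_X$ for the part of $x$ supported
in $X$. If $x\ne0$, let $v(x)=\min\supp x$ and let $\lc x$ be the coefficient
of $v(x)$. The maps $v$ and $\lc$ are multiplicative. For $H$ convex, the
\emph{initial part} of $x$ is $\ini_H(x)=(v(x)^{-1}x)|_H$. A product of two
elements $\ge1$ lies in $H$ only if both do, whence
\begin{equation}\label{eq:ini}
  \ini_H(xy)=\ini_H(x^{v(y)})\,\ini_H(y),
  \qquad
  \ini_H(x^g)=\bigl(\ini_{gHg^{-1}}(x)\bigr)^g .
\end{equation}

The Dieudonn\'e determinant $\det X$ of an invertible matrix over a division
ring is, up to sign, the product of the pivots in Gaussian elimination. It is
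well defined modulo commutators, and we only apply to it homomorphisms with
abelian range.

\subsection{The Fuglede--Kadison determinant}

Let $\cU(G)$ be the algebra of operators affiliated with the von Neumann
algebra of $G$. For a matrix $X$ over $\cU(G)$ with $n$ columns, let $\nu_X$
be the spectral measure of $(X^*X)^{1/2}$, of total mass $n$. Let $\cM$ be the
set of $x\in\cU(G)$ such that $\int\log^+t\,d\nu_x<\infty$. For $X$ over $\cM$
we put
\[
  \Delta(X)=\exp\int_{[0,\infty)}\log t\,d\nu_X,
  \qquad
  \Delta^+(X)=\exp\int_{(0,\infty)}\log t\,d\nu_X .
\]
The determinant conjecture says that $\Delta^+(A)\ge1$ for every matrix $A$
over $\Z G$.

We use the following results of Haagerup and Schultz \cite[Section 2]{hs}. The
set $\cM$ is an algebra, and $\Delta$ is multiplicative on $M_n(\cM)$. A
matrix $X$ is invertible in $M_n(\cM)$ iff $\Delta(X)>0$. Finally, there is a
measure $\beta_X$ on $\C$, the Brown measure, with
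$\int\log^+|w|\,d\beta_X<\infty$ and
$\log\Delta(X-zI)=\int\log|w-z|\,d\beta_X(w)$ for all $z\in\C$. Elementary
matrices have $\Delta=1$, being conjugate to their squares.

Bi-orderable groups are locally indicable. By \cite{jl}, the division closure
of $\C G$ in $\cU(G)$ is therefore a Hughes-free division ring. The ring
$D(G)$ is Hughes-free too, and Hughes-free division rings of fractions are
unique up to isomorphism over $\C G$ \cite{hughes,graeter}. We only need the
consequence: \emph{the inclusion $\C G\subseteq\cU(G)$ extends to an embedding
$D(G)\subseteq\cU(G)$}. It sends each $D(K)$ into $\cU(K)$. A unitary
character $\chi$ of $K$ induces a trace-preserving automorphism of $\cU(K)$,
with $g\mapsto\chi(g)g$. On $D(K)$ it coincides with the termwise twist of
series, since the two agree on $\C K$.

\begin{lemma}[Jensen]\label{lem:jensen}
Let $K\le G$ and let $\psi:K\to\Z$ be a homomorphism. Let $Y$ be a square
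matrix whose entries are finite sums of terms $hy$, with $h\in K$,
$\psi(h)>0$ and $y\in D(\ker\psi)\cap\cM$. Then $\Delta(I-Y)\ge1$.
\end{lemma}
\begin{proof}
Write $Y=\sum_{j\ge1}Y_j$ according to the value of $\psi$, and let $C$ be the
block companion matrix of the $Y_j$. For $|z|=1$, twisting by $z^\psi$ and
performing elementary operations gives
$\Delta(I-Y)=\Delta(I-\sum z^jY_j)=\Delta(I-zC)$. The mean of
$\log\Delta(I-zC)$ on the unit circle is $\int\log^+|w|\,d\beta_C\ge0$.
\end{proof}

\section{On well-orderings}
\label{sec:transport}

\subsection{Bounded sets of pairs}

The \emph{dual} of a family of subsets of a set $X$ consists of the subsets
which meet each member of the family in a finite set. A \emph{finiteness
structure} is a family equal to its bidual, and its members are called
\emph{finitary} \cite{ehrhard}. If $X$ is totally ordered, its well-ordered
subsets form a finiteness structure, whose dual consists of the reverse
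well-ordered subsets.

The transport lemma \cite[Section 3.2]{tv} concerns a relation into a set with
a finiteness structure, under which every point has a finitary image. It
states that the subsets with finitary image form a finiteness structure. We
apply it to the function $G\times G\to G$ given by $(g,h)\mapsto hg^{-1}$, and
call the resulting finitary sets \emph{bounded}. A set of pairs is thus
bounded when its displacements lie in a well-ordered set $\Omega$. Such a set
induces a finitary relation on each $G/H$, in the following strong sense.

\begin{lemma}\label{lem:finitary}
Let $H$ be convex, and let $\Omega\subseteq G$ and $W\subseteq G/H$ be
well-ordered. Then $\Omega W$ is well-ordered, and each coset belongs to
$\Omega x$ for only finitely many $x\in W$. Moreover, two cosets are joined by
only finitely many chains $x_0<\dots<x_k$ with $x_{i+1}\in\Omega x_i$.
\end{lemma}
\begin{proof}
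Every sequence $(\omega_i,x_i)$ in $\Omega\times W$ has a subsequence which is
nondecreasing in both coordinates. Along it, $\omega_ix_i$ is nondecreasing,
and strictly increasing if the $x_i$ are distinct. This proves the first two
claims. Next, $\omega x>x$ forces $\omega>1$. By Neumann's lemma and the first
claim, all chains starting from $x_0$ thus lie in one well-ordered set. There,
each point has finitely many possible predecessors. Reading chains backwards,
we conclude by K\"onig's lemma.
\end{proof}

Being a finitary relation would not be enough for our purpose.

\begin{counter}
In $G=\Z$, the relation $\{(2n,n):n\in\N\}$ preserves well-ordered sets and
has finite fibres. It has no least displacement, so it is not bounded. The
choice of pivot in Lemma~\ref{lem:ore} would be impossible for it.
\end{counter}

\subsection{Operators}

Fix a convex subgroup $H$, and a subgroup $T$ which contains and normalizes
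$H$. For $x\in V$, put $x[g]=(g^{-1}x)|_H\in\C((H))$, so that
$x=\sum_{gH}g\,x[g]$. Put $\bv(x)=v(x)H$ and $\bv(0)=\infty$. Right
multiplication by $T$ preserves the order of $G/H$.

\begin{definition}
An \emph{operator} is a map $u:G\to V$ such that $u(gt)=u(g)t$ for all
$t\in T$, and such that $\{(gH,hH):u(g)[h]\ne0\}$ is the image of a bounded
set of pairs. The latter means that $\supp u(g)\subseteq\Omega gH$ for all
$g$, with $\Omega$ well-ordered. We call $\Omega$ a \emph{bound}, the $u(g)$
the \emph{columns}, and the $u(g)[h]$ the \emph{entries} of $u$.
\end{definition}

We extend $u$ to $V$ by $u(x)=\sum_{gH}u(g)\,x[g]$. By
Lemma~\ref{lem:finitary} this sum is finite on each coset and lies in $V$. The
extension commutes with right multiplication by $\C((T))$. Operators form a
ring, in which the entries of a product are finite sums of products of
entries. This ring contains $V$, acting by left multiplication.

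We may \emph{replace the column} $u(g_0)$ by any series $x$, it being
understood that $u(g_0t)$ becomes $xt$ for all $t\in T$. The result is an
operator: add $(\supp x)g_0^{-1}$ to the bound.

We say $u$ has \emph{shift} $\omega$ if $\bv(u(g))=\omega gH$ for all $g$. Its
\emph{pivots} are then the entries $c_u(g)=u(g)[\omega g]$, and we have
$\bv(u(x))=\omega\bv(x)$ for all $x$. A nonzero series $r$ has shift $v(r)$
and pivots $c_r(g)=\ini_H(r^g)$. If $u'$ has shift $\omega'$, then $uu'$ has
shift $\omega\omega'$ and
\begin{equation}\label{eq:pivots}
  c_{uu'}(g)=c_u(\omega'g)\,c_{u'}(g).
\end{equation}

\begin{lemma}\label{lem:inverse}
An operator $u$ which has a shift is invertible. The entries of $u^{-1}$ lie
in the ring generated by $H$, the entries of $u$ and the inverses of its
pivots.
\end{lemma}
\begin{proof}
We may assume the shift is $1$. Then $u=d(1-e)$, where $d(g)=g\,c_u(g)$ and
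$\bv(e(g))>gH$ for all $g$. By Lemma~\ref{lem:finitary}, each entry of
$\sum_ke^k$ is a finite sum. The operator $e$ has a bound consisting of
elements $>1$, and the monoid they generate is a bound for $\sum_ke^k$.
\end{proof}

\subsection{Rational series}

A jump $(N,H)$ is a \emph{level} of $r\in V^\times$ if
$\ini_H(r)\ne\ini_N(r)$.

\begin{proposition}\label{prop:rational}
We have $D(G)\subseteq\cM$. Every nonzero $r\in D(G)$ has finitely many
levels, and $r|_H\in D(H)$ for all convex $H$.
\end{proposition}
\begin{proof}
For a jump $(N,H)$, let $\cP_H$ be the ring of finite sums of terms $hy$, with
$h\in H$ and $y\in D(N)\cap\cM$. Call a matrix over $\cP_H$ \emph{positive} if
all its terms have $\varphi(hN)>0$. Let $\cR_H$ be the set of series
$a(I-Y)^{-1}b$, where $a$ is a row, $b$ a column and $Y$ a positive matrix
over $\cP_H$. Approximating $\varphi$ by a rational homomorphism on a finitely
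generated subgroup of $H/N$, we see from Lemma~\ref{lem:jensen} that
$\cR_H\subseteq D(H)\cap\cM$.

The set $\cR_H$ is a ring. Sums are given by block diagonal matrices. The
product of the series given by $(a,Y,b)$ and $(a',Y',b')$ is given by
$\left(\begin{smallmatrix}Y&ba'\\0&Y'\end{smallmatrix}\right)$. This matrix is
positive once we replace $(a',Y',b')$ by $(a'h,Y'^h,h^{-1}b')$ with $h\in H$
large. We claim that
\begin{equation}\label{eq:claim}
  \text{if $0\ne r\in\cR_H$ and $\ini_N(r)$ is invertible in $\cM$,
  then $r^{-1}\in\cR_H$.}
\end{equation}
Indeed, assume $v(r)=1$ and $r=a(I-Y)^{-1}b$. Choose $k$ such that $aY^k$ and
$Y^kb$ are positive. Then $r=p+aY^k(I-Y)^{-1}Y^kb$, where $p\in\cP_H$ and
$p-r|_N$ is positive. The matrix
$\left(\begin{smallmatrix}I-Y&-Y^kb\\aY^k&p\end{smallmatrix}\right)$ thus has
the form $\diag(I,r|_N)(I-Y'')$ with $Y''$ positive, and $r^{-1}$ is the last
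entry of its inverse.

Call a ring $B$ with $\C G\subseteq B\subseteq D(G)\cap\cM$ \emph{good} if
every $x\in B$ satisfies $x|_H\in B\cap D(H)$ for each convex $H$, and
$x|_H\in\cR_H$ for each jump $H$. A nonzero element $x$ of a good ring has
finitely many levels. Otherwise, its levels being well-ordered, they would
contain an increasing sequence $(H_i)$. With $C=\bigcup H_i$, this contradicts
$\ini_C(x)\in D(C)=\bigcup D(H_i)$.

The ring $\C G$ is good, so there is a maximal good ring $B$. It suffices to
show that $B$ is a division ring. If not, take a nonzero non-unit $x\in B$
with the least number of levels, and with $v(x)=1$. It is not a scalar, so it
has a greatest level $(N,H)$. Then $x\in\cR_H$, and $x|_N$ has fewer levels,
hence is a unit of $B$. By \eqref{eq:claim}, the ring $B'$ generated by $B$
and $x^{-1}$ lies in $\cM$.

Let $C$ be convex, and view series as operators relative to $C$, with $T=C$.
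By \eqref{eq:ini}, each pivot $\ini_C(x^g)$ is conjugate either to $x$ or to
an element of $B$ with fewer levels. It is thus a unit of $B'$. By
Lemma~\ref{lem:inverse}, the entries of $x^{-1}$ lie in $B'\cap D(C)$. If $C$
is a jump they also lie in $\cR_C$, because \eqref{eq:claim} applies to the
pivots. Both properties pass to sums and products. Hence $B'$ is good, against
the maximality of $B$.
\end{proof}

In particular $\Delta$ is a homomorphism $D(G)^\times\to\R_{>0}$, and
$\Delta(X)=\Delta(\det X)$ for every invertible matrix $X$ over $D(G)$. For a
jump $(N,H)$ with normalizer $S$, put
\[
  m_H(f)=\log\frac{\Delta(f)}{\Delta(\ini_Nf)}
  \quad(f\in D(H)^\times),
  \qquad
  J_H(r)=\sum_{gS\in G/S}m_H\bigl(\ini_H(r^g)\bigr)
  \quad(r\in D(G)^\times).
\]
The term indexed by $gS$ vanishes unless $gHg^{-1}$ is a level of $r$. Both
maps are homomorphisms, by \eqref{eq:ini} and \eqref{eq:pivots}. Telescoping
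along the levels of $r$ gives the following formula.

\begin{corollary}\label{cor:split}
For $r\in D(G)^\times$ we have
$\log\Delta(r)=\log|\lc r|+\sum_HJ_H(r)$, where $H$ ranges over the jumps up
to conjugacy.
\end{corollary}

For $G=\Z$ this is Jensen's formula, with $J_\Z$ accounting for the zeros and
poles in the punctured unit disc. We will prove that $J_H(\det A)\ge0$.
Conjugate jumps cannot be treated separately.

\begin{counter}
Order $\Z\wr\Z=\langle t\rangle\wr\langle s\rangle$ lexicographically, with
$t>1$. The commutator $(1-2t)^{-1}(1-2t^s)$ represents the determinant of the
identity matrix. Its two levels contribute $-\log2$ and $\log2$.
\end{counter}

\section{Division and length}
\label{sec:euclid}

\subsection{Euclidean pairs}

Let $\GE_2(O)$ be the group generated by the elementary and the invertible
diagonal $2\times2$ matrices over a ring $O$.

\begin{definition}
A \emph{Euclidean pair} $(O,\ell)$ consists of a domain $O$ and a map
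$\ell:O\setminus\{0\}\to\N$ such that:
\begin{itemize}
\item $\ell(ab)=\ell(a)+\ell(b)$, and $\ell$ vanishes only on units;
\item for all $a,b\in O$ there is $U\in\GE_2(O)$ such that $(a,b)U$ has the
form $(c,0)$.
\end{itemize}
\end{definition}

In the second item we have $cO=aO+bO$. Hence every nonzero right ideal is
generated by any of its elements of least $\ell$. In particular $O$ has a
division ring $E$ of right fractions, and $\ell$ extends to a homomorphism
$E^\times\to\Z$.

\begin{example}
A discrete valuation ring with its valuation is a Euclidean pair. So is a skew
Laurent polynomial ring over a division ring, with $\ell$ the difference
between the extreme exponents.
\end{example}

\begin{lemma}\label{lem:class}
To each torsion $O$-module $M$ of finite length one can attach a class $\cl M$
in $E^\times/O^\times[E^\times,E^\times]$, multiplicatively in short exact
sequences, with the following properties. If $M\ne0$, then $\cl M$ is
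represented by a non-unit of $O$. If $X$ is a square matrix over $O$ which is
invertible over $E$, then $\coker X$ is torsion of finite length and
$\cl(\coker X)=\det X$.
\end{lemma}
\begin{proof}
A simple torsion module has the form $O/\pi O$, and we give it the class of
$\pi$. To see that this is well defined, let an isomorphism
$O/\pi'O\to O/\pi O$ send $1$ to $y$. Then $\pi O+yO=O$ and
$\pi'O=\{z:yz\in\pi O\}$. Choose $U\in\GE_2(O)$ with $(\pi,y)U=(1,0)$. Its
second column generates the kernel of $(\pi,y)$, so $U_{22}O=\pi'O$. Taking
determinants in
\[
  \begin{pmatrix}\pi&y\\0&1\end{pmatrix}U
  =\begin{pmatrix}1&0\\U_{21}&U_{22}\end{pmatrix}
\]
shows that $\pi$ and $\pi'$ have the same class. We extend $\cl$ by the
Jordan--H\"older theorem. The last claim holds for $1\times1$ matrices by
factorization into irreducibles, and in general by triangularization.
\end{proof}

Thus $\ell(M)=\ell(\cl M)$ is an additive and nonnegative function of $M$.

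\subsection{Regular operators}

\begin{definition}
A \emph{local situation} $(H,T,O,\ell)$ consists of a convex subgroup $H$, a
subgroup $T$ which contains and normalizes $H$, and a Euclidean pair
$(O,\ell)$. We require that $O$ is a subring of $\C((H))$ containing $H$, and
that $O$ and $\ell$ are invariant under conjugation by $T$.
\end{definition}

Fix a local situation. Let $L$ be the set of $x\in V$ such that $x[g]\in O$
for all $g$. It is a module over the ring $\Lambda=L\cap\C((T))$. Let $\cE$ be
the ring of operators with entries in $O$; it acts $\Lambda$-linearly on $L$.
We call $u\in\cE$ \emph{regular} if it has a shift and $c_u(g)\in O^\times$
outside finitely many cosets $gT$. We then put
\[
  |u|=\sum_{gT\in G/T}\ell(c_u(g)).
\]
By \eqref{eq:pivots}, products of regular operators are regular, and
$|uu'|=|u|+|u'|$.

The \emph{integral head} of $x\in V$ is the part of $x$ below the first coset
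$gH$ with $x[g]\notin O$. It is $x$ itself if there is no such coset.

\begin{lemma}\label{lem:Lambda}
The pair $(\Lambda,\ell\circ\ini_H)$ is Euclidean.
\end{lemma}
\begin{proof}
Additivity follows from \eqref{eq:ini}. If $\ini_H(x)$ is a unit of $O$, a
geometric series inverts $x$ in $\Lambda$. We reduce a row $(x,y)$ with
$x\ne0$ by induction on $\ell(\ini_Hx)$. Multiplying $x$ on the right by an
element of $T$, assume $\bv(x)=H$, and put $\alpha=x[1]$. Replace $y$ by
$y-xz$, where $z$ is the integral head of $x^{-1}y$. If now $y=0$, we are
done. Otherwise, after right multiplication by an element of $T$, we have
$\bv(y)=H$ and $\beta=y[1]\notin\alpha O$. Apply $U\in\GE_2(O)$ with
$(\alpha,\beta)U=(\alpha',0)$. Since $\alpha'O\supsetneq\alpha O$, we have
$\ell(\alpha')<\ell(\alpha)$.
\end{proof}

We still write $\ell(M)$ for the resulting additive function on
$\Lambda$-modules.

\begin{lemma}\label{lem:length}
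If $u$ is regular, then $L/uL$ is a torsion $\Lambda$-module of finite length,
and $\ell(L/uL)=|u|$.
\end{lemma}
\begin{proof}
We may assume the shift is $1$. Let $g_1T,\dots,g_kT$ be the cosets on which
the pivots are not units. Let $u'$ be the identity on these cosets and agree
with $u$ on the others. By Lemma~\ref{lem:inverse}, $u'$ is a unit of $\cE$.
Replacing $u$ by $u'^{-1}u$, we may assume that $u(g)=g$ outside the $g_iT$.
Write $u(g_j)|_{g_iT}=g_iX_{ij}$ with $X_{ij}\in\Lambda$. Then
$L/uL\cong\coker X$.

The matrix $X$ satisfies
\[
  \bv(X_{jj})=H,\qquad X_{jj}[1]=c_u(g_j),\qquad
  \bv(g_iX_{ij})>g_jH\quad(i\ne j).
\]
These conditions pass to the Schur complement of $X_{11}$. Indeed, for $i,j>1$
the correction term, when nonzero, satisfies
$\bv(g_iX_{i1}X_{11}^{-1}X_{1j})>\bv(g_1X_{1j})>g_jH$. Hence $X$ is
nonsingular and $\ell(\ini_H\det X)=\sum_j\ell(c_u(g_j))$. We conclude by
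Lemma~\ref{lem:class}.
\end{proof}

The next lemma is where boundedness is needed in full.

\begin{lemma}[Division]\label{lem:ore}
Let $a,b\in\cE$ with $a$ regular. There is a regular $u$ such that
$bu\in a\cE$.
\end{lemma}
\begin{proof}
Multiplying $a$ and $b$ on the left by an element of $G$, assume that $a$ has
shift $1$. We maintain four operators $p,q,s,u\in\cE$ such that:
\begin{itemize}
\item[(i)] $p$ and $u$ are regular of shift $1$;
\item[(ii)] $p-bs$ and $q-bu$ belong to $a\cE$;
\item[(iii)] for all $g,h\in G$, if $\bv(q(g))\le hH$ then $\bv(s(h))>gH$.
\end{itemize}
Initially $(p,q,s,u)=(a,b,0,1)$. We describe a round which ends either with
$q=0$, proving the lemma, or with a smaller value of $|p|\in\N$.

\emph{Reduction.} Let $z(g)$ be the integral head of $(p^{-1}q)(g)$. This
defines $z\in\cE$, with $\bv(z(g))\ge\bv(q(g))$. Replace $q$ by $q-pz$ and $u$
by $u-sz$, which preserves (ii). By (iii) we have $\bv((sz)(g))>gH$, so the
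shift and the pivots of $u$ do not change. No $\bv(q(g))$ decreases, so (iii)
still holds. In addition, we now have
\begin{equation}\label{eq:reduced}
  \bv(q(g))=hH\quad\Longrightarrow\quad q(g)[h]\notin c_p(h)O .
\end{equation}

\emph{Exchange.} Assume $q\ne0$. In a bound for $q$, take the \emph{least}
element $\omega$ such that $\bv(q(g_0))=\omega g_0H$ for some $g_0$. Then
\begin{equation}\label{eq:least}
  \bv(q(g))\ge\omega gH\qquad\text{for all }g.
\end{equation}
Put $h_0=\omega g_0$, $\alpha=p(h_0)[h_0]$ and $\beta=q(g_0)[h_0]$. Choose
$U\in\GE_2(O)$ with $(\alpha,\beta)U=(\alpha',0)$. By \eqref{eq:reduced},
$\ell(\alpha')<\ell(\alpha)$. Also $U_{22}\ne0$, since otherwise the second
column of $U$ would vanish. Replace the pairs of columns
\[
  \bigl(p(h_0),\,q(g_0)\bigr)\qquad\text{and}\qquad
  \bigl(s(h_0),\,u(g_0)\bigr)
\]
by their products with $U$. This preserves (ii), which says that certain
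columns lie in $aL$. The pivot of $p$ at $h_0$ becomes $\alpha'$, so $|p|$
decreases. The old $s(h_0)$ lies above $g_0H$ by (iii), so $u$ keeps shift $1$
and its pivot at $g_0$ is multiplied by $U_{22}$. Hence (i) holds.

It remains to check (iii). The new $q(g_0)$ lies strictly above $h_0H$. So no
$\bv(q(g))$ decreases, \eqref{eq:least} persists, and only the case $h=h_0t$
with $t\in T$ needs proof. In that case $\bv(s(h))\ge g_0tH$. If
$\bv(q(g))\le hH=\omega g_0tH$, then \eqref{eq:least} gives $gH\le g_0tH$.
Equality is impossible, because $q(g_0t)$ lies strictly above $hH$. Thus
$\bv(s(h))>gH$.
\end{proof}

\subsection{A Gauss lemma}

\begin{proposition}\label{prop:gauss}
Let $(H,T,O,\ell)$ be a local situation, let $k$ be a subring of $O\cap\C$,
and let $D_k\subseteq V$ be the division ring generated by $kG$. Assume that
each $r\in D_k^\times$ satisfies $\ini_H(r^g)\in O^\times$ outside finitely
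many cosets $gT$. Then
\[
  |r|=\sum_{gT\in G/T}\ell\bigl(\ini_H(r^g)\bigr)
\]
defines a homomorphism $D_k^\times\to\Z$. Its value on $\det A$ is nonnegative
for every square matrix $A$ over $kG$ which is invertible over $D_k$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:ore}, the regular operators form a right Ore set in $\cE$.
So the operators $cu^{-1}$, with $c\in\cE$ and $u$ regular, form a ring, in
which finitely many elements have a common denominator. If $r\in D_k^\times$
is such a fraction, then $c=ru$ is regular by \eqref{eq:pivots} and the
hypothesis, so $r^{-1}=uc^{-1}$ is a fraction too. As $kG\subseteq\cE$, every
element of $D_k$ is a fraction. By \eqref{eq:pivots}, the pivots of $r$ lie in
$E^\times$, we have $|r|=|c|-|u|$, and $r\mapsto|r|$ is a homomorphism.

After a permutation of columns, there is an upper unitriangular matrix $U_0$
over $D_k$ such that $AU_0$ is lower triangular, with diagonal
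$r_1,\dots,r_n$. Let $u_j$ be a common denominator for the $j$-th column of
$U_0$, and put $U=U_0\diag(u_1,\dots,u_n)$. Then $U$ and $AU$ are triangular
matrices over $\cE$, with regular diagonal entries $u_j$ and $r_ju_j$
respectively. By Lemma~\ref{lem:length},
\[
  \ell(L^n/UL^n)=\sum_j|u_j|,
  \qquad
  \ell(L^n/AUL^n)=\sum_j|r_j|+\sum_j|u_j| .
\]
Since $A$ is injective on $L^n$, it embeds the first module in the second,
with quotient $L^n/AL^n$. Hence $\sum_j|r_j|=\ell(L^n/AL^n)\ge0$.
\end{proof}

\begin{corollary}\label{cor:integer}
If a square matrix $A$ over $\Z G$ is invertible over $D(G)$, then $\lc\det A$
is a nonzero integer.
\end{corollary}
\begin{proof}
The matrix is invertible over $D_\Z\subseteq\Q((G))$, so $\lc\det A$ is
rational. For each prime number $p$, apply the proposition with $H=1$, $T=G$,
$O=\Z_{(p)}$ and the $p$-adic valuation. There is only one coset $gT$.
\end{proof}

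\section{The primes of a jump}
\label{sec:primes}

We now fix a jump $(N,H)$ with normalizer $S$, and write $\Gamma=H/N$
additively. By H\"older's theorem there is a homomorphism
$\sigma:S\to\R_{>0}$ with $\varphi(\gamma^s)=\sigma(s)\varphi(\gamma)$. Its
kernel $T$ acts trivially on $\Gamma$ and contains $H$.

For $\Theta\le\Gamma$, put $R(\Theta)=\bigoplus_{hN\in\Theta}hD(N)$. We call
\emph{lattice} a nonzero finitely generated subgroup of $\Gamma$. For a
lattice, $R(\Theta)$ is an iterated skew Laurent polynomial ring over $D(N)$,
hence a Noetherian domain. Every $R(\Theta)$ therefore has a division ring of
fractions $E(\Theta)\subseteq V$, and $E(\Gamma)=D(H)$.

We want to express $m_H$ through multiplicities to which
Proposition~\ref{prop:gauss} applies. Two obstacles are already present in a
small example.

\begin{counter}
Let $G=\Z[1/2]\rtimes\Z$, where $\Z$ acts by doubling, and let $H=\Z[1/2]$,
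with elements written $t^a$. The ideals generated by $1-t^{1/2^j}$ increase
strictly, so $R(\Gamma)$ is not part of a Euclidean pair. We may localize at
the trivial character, but all the conjugates of $1-t$ vanish there, and the
finiteness hypothesis of Proposition~\ref{prop:gauss} fails.
\end{counter}

Notice however that $m_H(1-t)=0$. We will see that the second obstacle only
concerns primes which do not contribute to $m_H$.

\subsection{Divisors}

Let $\psi:\Theta\to\R$ be a homomorphism. For nonzero $a\in R(\Theta)$, let
$a^-$ and $a^+$ be the sums of its terms on which $\psi$ is least and
greatest. Let $\deg_\psi a\ge0$ be the difference between these two values of
$\psi$, and put
\[
  m_\psi(a)=\log\frac{\Delta(a)}{\Delta(a^-)},
  \qquad
  \rho_\psi(a)=\frac{\lc a^+}{\lc a^-}.
\]
All three maps extend to homomorphisms on $E(\Theta)^\times$. We write
$m=m_\varphi$, which is $m_H$, and $\rho=\rho_\varphi$. Since $\varphi$ is
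injective, $\deg_\varphi=\varphi\circ\delta$ for a homomorphism $\delta$ with
values in $\Theta$. If $\Theta$ is a lattice and $f\in E(\Theta)^\times$, then
for all $\psi$ in an open cone around $\varphi$, depending on $f$,
\begin{equation}\label{eq:cone}
  \deg_\psi f=\psi(\delta f),\qquad m_\psi(f)=m(f),\qquad
  \rho_\psi(f)=\rho(f).
\end{equation}

For nonzero $\psi:\Theta\to\Q$, let $R_\psi(\Theta)$ be the Ore localization
of $R(\Theta)$ at $R(\ker\psi)\setminus\{0\}$. If $\Theta$ is a lattice, this
is a skew Laurent polynomial ring over $E(\ker\psi)$. The maps $\deg_\psi$,
$m_\psi$ and $\rho_\psi$ are trivial on its units. On its other nonzero
elements, $\deg_\psi>0$, and $m_\psi\ge0$ by Lemma~\ref{lem:jensen}.

Let $\Theta$ be a lattice of rank $d$, and let $M$ be a finitely generated
torsion $R(\Theta)$-module. The localization $M_\psi=M\otimes R_\psi(\Theta)$
has finite length and is exact in $M$. We call $M$ \emph{negligible} if
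$M_\psi=0$ for all nonzero $\psi:\Theta\to\Q$.

\begin{lemma}\label{lem:negligible}
If $M_{\psi_i}=0$ for a basis $\psi_1,\dots,\psi_d$ of $\Hom(\Theta,\Z)$, then
$M$ is negligible.
\end{lemma}
\begin{proof}
We may assume $d\ge2$, and use the $\psi_i$ as coordinates. For $y\in M$, let
$y_n$ be the dimension of the $D(N)$-span of the $yh$ with $hN\in[-n,n]^d$.
For each $i$, some nonzero $a_i\in R(\ker\psi_i)$ annihilates $y$.

Consider one orthant, say $\N^d$, ordered by total degree and then
lexicographically. We may translate $a_i$ inside $\ker\psi_i$ so that its
exponents lie in $\N^d$. Let $e_i$ be the greatest of them; its $i$-th
coordinate is zero. The relations $ya_ih=0$ express every $yh$ with exponent
in $e_i+\N^d$ through those with smaller exponents. An exponent outside all
the $e_i+\N^d$ has at least two coordinates bounded by a constant. Hence
$y_n=O(n^{d-2})$.

If $M_\psi\ne0$, then some $y$ has zero annihilator in $R(\ker\psi)$, and
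$y_n$ grows at least like $n^{d-1}$, a contradiction.
\end{proof}

Consider the category of finitely generated torsion modules, modulo the
negligible ones. By the lemma, the length of $M$ in this category is at most
the sum of the lengths of the $M_{\psi_i}$. We call its simple objects the
\emph{primes} of $\Theta$. They freely generate its Grothendieck group
$\Div(\Theta)$.

The map $a\mapsto[R(\Theta)/aR(\Theta)]$ extends to a homomorphism $\partial$
from $E(\Theta)^\times$ to the Grothendieck group of finitely generated
torsion modules. It is onto, by the localization sequence \cite{quillen},
since $G_0(R(\Theta))\cong\Z$ by the rank \cite[Chapter 12]{mr}. So it induces
a surjection $\dv:E(\Theta)^\times\to\Div(\Theta)$.

\begin{lemma}\label{lem:effective}
Let $f\in E(\Theta)^\times$ with $\dv f\ge0$. For nonzero rational $\psi$, we
have $\deg_\psi f\ge0$, with equality iff $P_\psi=0$ for all primes $P$ of
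$\dv f$. Moreover $m(f)\ge0$. If $\dv f=0$, then $m$, $\delta$ and $\rho$ are
trivial on $f$. Otherwise $\varphi(\delta f)>0$.
\end{lemma}
\begin{proof}
Write $\dv f=[M]$. By Lemma~\ref{lem:class} for $R_\psi(\Theta)$, the class of
$f$ modulo units and commutators is $\cl M_\psi$. This class is trivial if
$M_\psi=0$, and is otherwise represented by a non-unit. This gives the first
claim, and the next two follow by \eqref{eq:cone}. Finally, assume $M$ is not
negligible. Every nonempty open cone contains a basis of $\Hom(\Theta,\Z)$, so
$\delta f\ne0$ by Lemma~\ref{lem:negligible}. As $\psi(\delta f)\ge0$ for
rational $\psi$ near $\varphi$, and $\varphi$ is injective, we get
$\varphi(\delta f)>0$.
\end{proof}

Thus $m$, $\delta$, $\rho$ and $\deg_\psi$, for rational $\psi$, are defined
on $\Div(\Theta)$. The \emph{slope} of a prime $P$ is
\[
  \kappa(P)=m(P)/\varphi(\delta P)\ \ge0 .
\]

\subsection{Change of lattice}

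Let $\Theta\subseteq\Theta'$ be lattices. The functor
$M\mapsto M\otimes_{R(\Theta)}R(\Theta')$ is exact and compatible with
$\partial$. If $[M]=\partial f$, then by Lemma~\ref{lem:effective} each of the
two modules is negligible iff $\delta f=0$. So this functor preserves and
reflects negligibility. It induces a map $\Div(\Theta)\to\Div(\Theta')$
compatible with $\dv$. Let $\Div(\Gamma)$ be the direct limit.

The group $S$ acts on $\Div(\Gamma)$. It preserves $m$ and $\rho$, and
\begin{equation}\label{eq:slope}
  \kappa(P^s)=\kappa(P)/\sigma(s).
\end{equation}
Its subgroup $T$ permutes the primes of each lattice, and also preserves
$\delta$ and $\deg_\psi$. The unitary characters $\chi$ of a lattice permute
its primes as well. They preserve $m$, $\delta$ and $\deg_\psi$, whereas
\begin{equation}\label{eq:twist}
  \rho(P^\chi)=\chi(\delta P)\,\rho(P).
\end{equation}

\begin{lemma}\label{lem:splitting}
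The image in $\Div(\Theta')$ of a prime $P$ of $\Theta$ has the form
$e(Q_1+\dots+Q_c)$, where $e\ge1$ and the $Q_i$ form one orbit under the group
$X$ of unitary characters of $\Theta'/\Theta$. If the images of two primes of
$\Theta$ share a prime, then these two primes are conjugate under $H$.
\end{lemma}
\begin{proof}
Represent $P$ by a module $M$ with no nonzero negligible submodule. The
induced module $M'$ is graded by $\Theta'/\Theta$, and $X$ acts on it
semilinearly. The $X$-stable submodules are the graded ones, that is, those
induced from submodules of $M$. In particular the largest negligible submodule
of $M'$ is zero. Take a submodule of $M'$ which represents a prime $Q$. The
sum of its $X$-translates is induced from a nonzero submodule of $M$, so it
has negligible quotient. In the quotient category, $M'$ is thus a direct sum
of primes $Q^\chi$. Their multiplicities are equal, by $X$-invariance.

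If two such induced modules share a prime, they have isomorphic nonzero
submodules. Over $R(\Theta)$, each is a direct sum of $H$-conjugates of the
module it is induced from. A nonzero submodule of a direct sum has a nonzero
submodule which embeds in one summand. Applying this twice, we find that
conjugates of the two original modules have isomorphic nonzero submodules.
They then represent the same prime.
\end{proof}

For a prime $P$ of $\Theta$, let $\mu_P:\Div(\Theta)\to\Z$ be the sum of the
multiplicities of the primes in the $T$-orbit of $P$.

\begin{lemma}\label{lem:multiplicity}
Some positive multiple of $\mu_P$ extends to a $T$-invariant homomorphism
$\ell:\Div(\Gamma)\to\Z$, such that $\ell(Q)\ge0$ for each prime $Q$ of each
lattice. Moreover, if $\ell(Q)>0$ then $\kappa(Q)=\kappa(P)$, and
$\deg_\psi Q>0$ for every $\psi:\Gamma\to\Q$ with $\deg_\psi P>0$.
\end{lemma}
\begin{proof}
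Exhaust $\Gamma$ by lattices $\Theta=\Theta_1\subseteq\Theta_2\subseteq\cdots$.
Put $P_1=P$, choose a prime $P_{k+1}$ of $\Theta_{k+1}$ in the image of $P_k$,
and write $\mu_k=\mu_{P_k}$. By the second part of Lemma~\ref{lem:splitting},
$\mu_{k+1}$ restricts on $\Div(\Theta_k)$ to $n_k\mu_k$, for an integer
$n_k\ge1$. We show that $\mu_k(P)=n_1\cdots n_{k-1}$ is bounded.

Write the image of $P$ in $\Div(\Theta_k)$ as $e(Q_1+\dots+Q_c)$. Then
$\delta P=ec\,\delta P_k$. The order $o$ of $\delta P_k$ in $\Theta_k/\Theta$
thus divides $ec$, and $ec/o$ divides $\delta P$ in $\Theta$. Since
$\delta P\ne0$, the integer $ec/o$ is bounded independently of $k$. By
\eqref{eq:twist}, $\rho$ takes $o$ values on the $Q_i$, each of them $c/o$
times. As $\rho$ is $T$-invariant, we get $\mu_k(P)\le ec/o$.

Hence $n_k=1$ for large $k$, and we put $\ell=\lim\mu_k$. If $\ell(Q)>0$, the
image of $Q$ contains a $T$-conjugate of $P_k$ for large $k$. By
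Lemma~\ref{lem:splitting}, the triples $(m,\varphi\circ\delta,\deg_\psi)$ of
$Q$, $P_k$ and $P$ are then positively proportional.
\end{proof}

\subsection{Positivity}

We write $\ell(f)$ for $\ell(\dv f)$.

\begin{lemma}\label{lem:situation}
Let $P$ and $\ell$ be as in Lemma~\ref{lem:multiplicity}. There is a ring $O$
containing $R(\Gamma)$ such that $(H,T,O,\ell)$ is a local situation. If
$\kappa(P)>0$, it satisfies the hypothesis of Proposition~\ref{prop:gauss}
with $k=\C$.
\end{lemma}
\begin{proof}
Since $P$ is not negligible, there is $\psi:\Gamma\to\Q$ with
$\deg_\psi P>0$. If $b\in R(\ker\psi)$ is nonzero, all the primes of $\dv b$
have $\deg_\psi=0$, so $\ell(b)=0$. Hence $\ell\ge0$ on $R_\psi(\Gamma)$. This
ring is a directed union of skew Laurent polynomial rings over division rings,
so its rows can be reduced by $\GE_2$.

Let $\Sigma$ be the set of nonzero $b\in R_\psi(\Gamma)$ with $\ell(b)=0$. For
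$b\in\Sigma$ and $a\in R_\psi(\Gamma)$, choose $U\in\GE_2(R_\psi(\Gamma))$
with $(b,a)U=(c,0)$. The determinant of
$\left(\begin{smallmatrix}b&a\\0&1\end{smallmatrix}\right)U$ gives
$\ell(c)+\ell(U_{22})=0$. So $U_{22}\in\Sigma$ and $aU_{22}=-bU_{12}$, which
is the right Ore condition. Let $O=R_\psi(\Gamma)\Sigma^{-1}$. This ring is
$T$-invariant, and $\ell$ is nonnegative on it and vanishes only on units. Its
rows are reduced by clearing denominators and then working in
$R_\psi(\Gamma)$.

Now let $r\in D(G)^\times$. By Proposition~\ref{prop:rational}, we have
$\ini_H(r^g)\in D(N)^\times\subseteq O^\times$ outside finitely many cosets
$gS$. For each of these, write $\ini_H(r^g)=ab^{-1}$ with $a,b\in R(\Gamma)$.
For $s\in S$, the element $\ini_H(r^{gs})=a^s(b^s)^{-1}$ is a unit of $O$
unless $\ell(Q^s)>0$ for one of the finitely many primes $Q$ of $\dv(ab)$, in
a fixed lattice. By \eqref{eq:slope}, this requires
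$\kappa(Q)=\sigma(s)\kappa(P)$. If $\kappa(P)>0$, that equation determines
$sT$.
\end{proof}

\begin{proposition}\label{prop:positive}
If a square matrix $A$ over $\C G$ is invertible over $D(G)$, then
$J_H(\det A)\ge0$.
\end{proposition}
\begin{proof}
Let $r$ represent $\det A$. Let $f$ be the product of the $\ini_H(r^g)$, over
representatives of the cosets $gS$ such that $gHg^{-1}$ is a level of $r$.
Then $J_H(r)=m(f)$. For every $\ell$ attached to a prime of positive slope,
Proposition~\ref{prop:gauss} and Lemma~\ref{lem:situation} give
\begin{equation}\label{eq:orbit}
  \sum_{sT\in S/T}\ell(f^s)\ge0 .
\end{equation}

Write $\dv f=\sum n_QQ$ in some lattice, and choose a set $\mathcal K$ of
representatives of $\R_{>0}/\sigma(S)$. By \eqref{eq:slope}, for each $Q$ of
positive slope there is exactly one coset $s_QT$ with
$\kappa(Q^{s_Q})\in\mathcal K$. In a large enough lattice, form the divisor
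\[
  Z=\sum_{\kappa(Q)>0}n_Q\,Q^{s_Q}.
\]
We have $m(Z)=m(f)$, since $m$ is $S$-invariant and vanishes on primes of
slope zero. By Lemma~\ref{lem:splitting}, each prime $P$ of $Z$ has its slope
in $\mathcal K$. For the corresponding $\ell$, we thus have $\ell(Q^s)=0$
unless $\kappa(Q)>0$ and $sT=s_QT$. So the sum in \eqref{eq:orbit} equals
$\ell(Z)$, and $\mu_P(Z)\ge0$. Finally $m(Z)=\sum\mu_P(Z)\,m(P)\ge0$, where
$P$ ranges over the primes of $Z$ up to $T$-conjugacy.
\end{proof}

\section{The determinant conjecture}
\label{sec:main}

The results above settle the case of nonsingular square matrices. To reach the
others, we add one jump on top of $G$. Let $G'=\langle z\rangle\times G$ with
$z$ of infinite order, ordered lexicographically so that $z>G$. Then $(G,G')$
is a jump, and the remaining jumps of $G'$ are those of $G$.

\begin{lemma}\label{lem:singular}
Let $A$ be any matrix over $\C G$, and let $B=A^*A$. Then $B+zI$ is invertible
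over $D(G')$, and $\Delta^+(A)^2=\Delta\bigl(\ini_G\det(B+zI)\bigr)$.
\end{lemma}
\begin{proof}
Every matrix over $D(G)$ is equivalent to one of the form $I\oplus0$, so its
rank over $D(G)$ is its von Neumann rank. As $B$ is self-adjoint, $B$ and
$B^2$ have the same rank. By Fitting's lemma, $B=W(B_1\oplus0)W^{-1}$ with $W$
and $B_1$ invertible over $D(G)$.

Let $\Pi$ be the orthogonal projection onto $\ker B$, and let
$\Pi'=W(0\oplus I)W^{-1}$. Both annihilate $B$ on either side. Over $\cU(G)$
we have $I-\Pi'=(B+\Pi')^{-1}B$ and $I-\Pi=B(B+\Pi)^{-1}$, whence
$\Pi=\Pi'\Pi=\Pi'$. Therefore
\[
  \Delta^+(A)^2=\Delta(B+\Pi)=\Delta(B_1).
\]
On the other hand, $B+zI$ is similar to $B_1(I+zB_1^{-1})\oplus zI$. In the
elimination of $I+zB_1^{-1}$, each pivot is $1$ plus terms of positive degree
in $z$. So $B+zI$ is invertible, and the homomorphism $\Delta\circ\ini_G$
takes the value $\Delta(B_1)$ on its determinant.
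\end{proof}

We can now collect the results of the previous sections.

\begin{theorem}\label{thm:main}
Let $G$ be a bi-ordered group.
\begin{enumerate}
\item If a square matrix $A$ over $\C G$ is invertible over $D(G)$, then
$\Delta(A)\ge|\lc\det A|$. Equality holds if $A$ is invertible over $\C G$.
\item Every matrix $A$ over $\Z G$, of any shape and rank, satisfies
$\Delta^+(A)\ge1$.
\end{enumerate}
Hence every bi-orderable group satisfies the determinant conjecture.
\end{theorem}
\begin{proof}
The first inequality follows from Corollary~\ref{cor:split} and
Proposition~\ref{prop:positive}. If $A$ is invertible over $\C G$, applying it
to $A^{-1}$ gives equality.

For the second item, let $r$ represent $\det(A^*A+zI)$. Apply
Corollary~\ref{cor:split} in $G'$, and subtract from both sides the term
$J_{G'}(r)=\log\Delta(r)-\log\Delta(\ini_Gr)$. With Lemma~\ref{lem:singular},
this gives
\[
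  2\log\Delta^+(A)=\log|\lc r|+\sum_{H\le G}J_H(r).
\]
The matrix $A^*A+zI$ has its entries in $\Z G'$. So the first term is
nonnegative by Corollary~\ref{cor:integer}, and the others by
Proposition~\ref{prop:positive}.
\end{proof}

\begin{example}
The counter-example of \cite{openai} is an integral matrix which is invertible
over the rational group ring and whose determinant lies strictly between $0$
and $1$. Over a bi-ordered group, any integral matrix $A$ which is invertible
over $\Q G$ has $\Delta(A)=|\lc\det A|$, a positive integer.
\end{example}

\begin{example}
Consider the increasing homeomorphisms of $[0,1]$ made of finitely many
real-analytic diffeomorphisms between closed intervals. They form a bi-ordered
group, in which an element is positive if its graph first leaves the diagonal
upwards. This group thus satisfies the determinant conjecture. So does Monod's
group of piecewise projective homeomorphisms of the line, which is
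bi-orderable \cite{monod}.
\end{example}

The conjecture passes to subgroups, to directed limits and colimits, and to
extensions with amenable quotient \cite{schick}, \cite[Section 13.2]{lueck}.
It therefore holds for all groups obtained from bi-orderable ones by these
operations, and in particular for virtually bi-orderable groups.

\end{document}
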